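\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{corI}{Corollary 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remI}{Remark 1}
\newtheorem*{remII}{Remark 2}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\fq}{\mathfrak q}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The sharp domination inequality for the Dirac operator]
{The sharp domination inequality for the Dirac operator
with an arbitrary charge distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH_0$ be the free Dirac operator on $\R^3$, and let
$V_\mu=\mu\star|x|^{-1}$ be the Coulomb potential of an arbitrary
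nonnegative measure of total mass $\nu$. We prove the sharp estimate
$$
\big\|V_\mu^{1/2}(\cH_0-\lambda)^{-1}V_\mu^{1/2}\big\|
\le\frac{\nu}{\sqrt{1-\lambda^2}},\qquad -1<\lambda<1 .
$$
It follows that for $\nu<1$ the lowest eigenvalue of $\cH_0-V_\mu$ in the
gap is at least $\sqrt{1-\nu^2}$, with equality only for a point charge.
This proves the conjecture of Esteban, Lewin and S\'er\'e, and shows that
the critical total charge equals $1$ regardless of the shape of $\mu$.
We obtain the corresponding results in every dimension $n\ge2$, for matrix
potentials dominated by $V_\mu$, and in the form of sharp Hardy
inequalities. The main step is a weighted inequality in which the kinetic
and the potential energy are centered at two different points.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much charge, distributed in an arbitrary way, is
dominated by the kinetic energy of a relativistic electron, and which
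distribution of a given total charge binds the electron most strongly.

To be specific, let $n\ge2$, and let $\sigma_1,\dots,\sigma_n$ be Hermitian
$N\times N$ matrices with $\sigma_i\sigma_j+\sigma_j\sigma_i=2\delta_{ij}$.
The free Dirac operator of unit mass acts on $\C^{2N}$-valued functions by
$$
\cH_0=\begin{pmatrix} I&-iP\\ -iP&-I\end{pmatrix},
\qquad P=\sigma\cdot\nabla .
$$
Its spectrum is $\R\setminus(-1,1)$. In the physical case $n=3$, the
$\sigma_j$ are the Pauli matrices. For a finite nonnegative measure
$\mu\ne0$ on $\R^n$ we set
$$
V_\mu(x)=\int_{\R^n}\frac{d\mu(a)}{|x-a|},\qquad \nu=\mu(\R^n),
\qquad\text{and we write}\quad k=\frac{n-1}2 .
$$

For a spinless particle the kinetic energy is $\sqrt{-\Delta}$. Maz'ya and
Verbitsky \cite{MV} described all potentials $Q$ for which
$\sqrt{-\Delta}+Q$ is bounded from the Sobolev space $W_2^{1/2}(\R^n)$ to
$W_2^{-1/2}(\R^n)$. If $Q$ is real and its form bound is less than $1$, the
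KLMN Theorem then produces a self-adjoint operator. For $Q=-V_\mu$ the best
form bound in terms of $\nu$ is found at once from Kato's inequality
(see \cite{He}), since the potential energy is linear in $\mu$ and the
kinetic energy is invariant under translations. For the same reason the
ground state energy is a concave function of $\mu$, so that it is smallest
for a point charge.

Applied to the entries of $Q$, the criterion of \cite{MV} also decides when
$\cH_0+Q$ is bounded between these spaces. However, the kinetic energy is
now indefinite. The KLMN condition has to be replaced by the
{\it invertibility\/} of $\cH_0+Q-\lambda$, the eigenvalues in the gap are
saddle values rather than minima, and the concavity argument is lost.

Esteban, Lewin and S\'er\'e \cite{ELS1}, \cite{ELS2}, \cite{ELS3}
conjectured that the point charge is extremal nevertheless: if $n=3$ and
$\nu<1$, then the lowest eigenvalue of $\cH_0-V_\mu$ in $(-1,1)$ satisfies
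\begin{equation}\label{E:conj}
\lambda_1(\cH_0-V_\mu)\ge\sqrt{1-\nu^2}.
\end{equation}
A weaker form of their conjecture concerns the critical charge $\nu_1$,
below which no eigenvalue can dive into the lower continuum, whatever the
shape of $\mu$. It asserts that $\nu_1=1$. It is shown in \cite{ELS2} that
$\nu_1^2$ is the best constant in the inequality
\begin{equation}\label{E:nu1}
\nu_1^2\int_{\R^3}V_\mu\,|u|^2\,dx\le
\int_{\R^3}\frac{|\sigma\cdot\nabla u|^2}{V_\mu}\,dx,
\end{equation}
taken over all $u\in C_0^\infty$ and all probability measures $\mu$, and
that
$$
0.906\approx\frac{2}{\pi/2+2/\pi}\le\nu_1\le1 .
$$
The lower bound comes from the inequality for the Brown--Ravenhall operator
\cite{EPS}, \cite{Tix}. It is also proved in \cite{ELS2} that, for
$\nu<\nu_1$, an extremal measure exists and is concentrated on a compact set
of Lebesgue measure zero.

Potentials dominated by a {\it single\/} Coulomb term $\nu/|x|$ are well
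understood. (See \cite{Nen}, \cite{Kat}, \cite{DES}, \cite{DELV},
\cite{ADV}, \cite{CPV}.) By Newton's theorem this covers spherically
symmetric $\mu$. Those results rely on the rotational symmetry of the
majorant. To our knowledge, both forms of the conjecture have remained open
for general $\mu$, and \eqref{E:conj} has been open even for two point
charges.

Our main results are the next two theorems. The precise meaning of the
operator products is explained in Sec.~3.

\begin{thmI}
Let $n\ge2$ and $-1<\lambda<1$. Let $\mu$ and $\mu'$ be finite nonnegative
measures on $\R^n$ of total masses $\nu$ and $\nu'$. Then
\begin{equation}\label{E:main}
\big\|V_\mu^{1/2}\,(\cH_0-\lambda)^{-1}\,V_{\mu'}^{1/2}\big\|_{L_2\to L_2}
\le\frac{\sqrt{\nu\nu'}}{k\sqrt{1-\lambda^2}} .
\end{equation}
Equality holds if $\mu$ and $\mu'$ are concentrated at the same point.
\end{thmI}

\begin{thmII}
Let $n\ge2$ and $0<\nu=\mu(\R^n)<k$, and put
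$\lambda_\nu=\sqrt{1-\nu^2/k^2}$. Let $Q$ be a measurable $2N\times2N$
matrix function with $\|Q(x)\|\le V_\mu(x)$ a.e.

{\rm(i)} For $-\lambda_\nu<\lambda<\lambda_\nu$, the operator
$\cH_0+Q-\lambda$ is an isomorphism of $W_2^{1/2}$ onto $W_2^{-1/2}$.

{\rm(ii)} If $Q$ is Hermitian, then $\cH=\cH_0+Q$ is self-adjoint in $L_2$
on the domain $\{\psi\in W_2^{1/2}:\ (\cH_0+Q)\psi\in L_2\}$, and has no
spectrum in $(-\lambda_\nu,\lambda_\nu)$. If in addition $Q\le0$, then $\cH$
has no spectrum in $(-1,\lambda_\nu)$.

{\rm(iii)} The number $\lambda_\nu$ is an eigenvalue of $\cH_0-V_\mu$ if and
only if $\mu$ is concentrated at one point.
\end{thmII}

For $n=3$ we have $k=1$, and $\cH_0-V_\mu$ is the distinguished
self-adjoint extension studied in \cite{ELS1}. Thus Theorem II proves
\eqref{E:conj} and identifies the case of equality. In particular, the
ground state of a one-electron molecule with nuclear charges
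$\nu^{(1)},\dots,\nu^{(M)}$ of sum less than $1$ lies above that of the
united atom, wherever the nuclei are placed.

The proof of Theorem I begins with the observation that the square of the
norm in \eqref{E:main} is convex in each of the two measures {\it
separately}. It is therefore enough to treat two point charges, one on each
side of the resolvent. This leads to the two-center inequality
\begin{equation}\label{E:two}
k^2(1-\lambda^2)\int_{\R^n}\frac{|\psi|^2}{|x-a|}\,dx\le
\int_{\R^n}|x-b|\,\big|(\cH_0-\lambda)\psi\big|^2\,dx,
\qquad\psi\in C_0^\infty,
\end{equation}
for arbitrary $a,b\in\R^n$. When $a=b$ and $n=3$, it is due to Kato
\cite{Kat} for $\lambda=0$ (see also \cite{ADV}), and to Cassano,
Pizzichillo and Vega \cite{CPV} for general $\lambda$.

We prove \eqref{E:two} in Sec.~2. A duality argument converts it into a
bilinear estimate for two spinors. Each of them is resolved along the
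direction from its own center, which makes its energy a sum of two scalar
Schr\"odinger forms. In the elliptic coordinates with foci $a$ and $b$,
classical in the nonrelativistic two-center problem, these four forms have
explicit positive supersolutions, and the estimate reduces to a pointwise
inequality.

Theorem II yields sharp Hardy inequalities, up to and including the critical
charge.

\begin{corI}
Let $n\ge2$, $0<\nu=\mu(\R^n)\le k$, and $\lambda_\nu=\sqrt{1-\nu^2/k^2}$.
Then, for all $u\in C_0^\infty(\R^n;\C^N)$,
\begin{equation}\label{E:hardy}
\int_{\R^n}V_\mu\,|u|^2\,dx\le
\int_{\R^n}\frac{|\sigma\cdot\nabla u|^2}{1+\lambda_\nu+V_\mu}\,dx
+(1-\lambda_\nu)\int_{\R^n}|u|^2\,dx .
\end{equation}
For every probability measure $\mu$,
\begin{equation}\label{E:hardy0}
k^2\int_{\R^n}V_\mu\,|u|^2\,dx\le
\int_{\R^n}\frac{|\sigma\cdot\nabla u|^2}{V_\mu}\,dx .
\end{equation}
In particular, $\nu_1=1$ in \eqref{E:nu1}.
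\end{corI}

For a point charge in $\R^3$ these are the inequalities of \cite{DES} and
\cite{DELV}.

\begin{remI}
The block form of $\cH_0$ involves no loss of generality. Given any Dirac
operator $-i\alpha\cdot\nabla+\beta$, take $\sigma_j=\alpha_j$. The map
$\psi\mapsto\big(\frac{1+\beta}2\psi,\frac{1-\beta}2\psi\big)$ identifies it
with a direct summand of $\cH_0$. Hence our results apply to the usual
$2\times2$ Dirac operator in the plane, where the critical charge is
$k=1/2$.
\end{remI}

\begin{remII}
In the momentum representation, \eqref{E:two} is a sharp form bound,
relative to $\sqrt{-\Delta}$, for an oscillating matrix potential. It is
thus an instance of the problem with indefinite weights considered in
\cite{MV}, and the cancellation in the weight is essential. See
Corollary~\ref{C:mult} below.
\end{remII}

\section{The two-center inequality}

We use the same symbols $L_2$, $W_2^m$, $C_0^\infty$ for spaces of scalar
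and of vector functions, and $\langle\cdot,\cdot\rangle$ for the inner
product of $L_2$. The operator $P$ is skew-adjoint, and $P^2=\Delta$. We
recall Kato's inequality \cite{He}: for $n\ge2$,
\begin{equation}\label{E:kato}
\int_{\R^n}\frac{|u|^2}{|x-a|}\,dx\le c_n\,\|u\|^2_{W_2^{1/2}},
\qquad a\in\R^n .
\end{equation}

Throughout this section
$$
r=|x-b|,\qquad s=|x-a| .
$$
Given $\kappa>0$ and $0<\gamma\le k$, we define for $\C^N$-valued functions
\begin{align*}
\fq_{r,s}[g]&=\int_{\R^n}r\,|(\kappa-P)g|^2\,dx
-(k^2-\gamma^2)\int_{\R^n}\frac{|g|^2}{s}\,dx,\\
\fq_{s,r}[h]&=\int_{\R^n}s\,|(\kappa-P)h|^2\,dx
-(k^2-\gamma^2)\int_{\R^n}\frac{|h|^2}{r}\,dx .
\end{align*}
We will deduce \eqref{E:two} from the following bilinear estimate.

\begin{lemma}\label{L:bil}
Let $a\ne b$, $\kappa>0$ and $0<\gamma\le k$. Then, for all Schwartz
functions $g,h:\R^n\to\C^N$,
\begin{equation}\label{E:bil}
4\gamma\kappa\,|\langle g,h\rangle|\le\fq_{r,s}[g]+\fq_{s,r}[h].
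\end{equation}
\end{lemma}

Its proof requires some preparation. The statement is invariant under
Euclidean motions, which replace the $\sigma_j$ by another system of the
same kind, and under dilations, which only change $\kappa$. So we may assume
that
$$
a=(0,\dots,0,1),\qquad b=(0,\dots,0,-1).
$$
By a cut-off it suffices to consider $g,h\in C_0^\infty$. On functions
supported in a fixed ball, both sides of \eqref{E:bil} are continuous in
$W_2^1$. Sets of codimension two have zero $W_2^1$-capacity. Hence we may
assume that $g$ and $h$ vanish near the $x_n$-axis if $n\ge3$, and near the
points $a$, $b$ if $n=2$.

We first separate the variables transversal to the axis. Write
$x=(\varrho\,\omega,z)$ with $\varrho>0$, $\omega\in S^{n-2}$, and put
$\sigma_\omega=\sum_{j<n}\omega_j\sigma_j$. Then
$$
P=\sigma_n\partial_z+\sigma_\omega\Big(\partial_\varrho
+\frac{n-2}{2\varrho}-\frac{M}{\varrho}\Big),\qquad
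M=\frac{n-2}2-\sum_{i<j<n}\sigma_i\sigma_j(x_i\partial_j-x_j\partial_i).
$$
Here $M$ is the spherical Dirac operator (see, e.g., \cite{DSS}). It is
self-adjoint in $L_2(S^{n-2};\C^N)$, commutes with $\sigma_n$, anticommutes
with $\sigma_\omega$, and its spectrum consists of eigenvalues of the form
$\pm(\frac{n-2}2+j)$, $j=0,1,\dots$. (For $n=3$, $\sigma_3M$ is the third
component of the total angular momentum.) Consequently,
$L_2(S^{n-2};\C^N)$ has an orthonormal basis made of pairs
$Y,\ \sigma_\omega Y$ such that
$$
\sigma_nY=Y,\qquad MY=mY,\qquad |m|\ge k-\tfrac12 .
$$
On functions of the form
$\varrho^{-(n-2)/2}\big(g_1(\varrho,z)\,Y+g_2(\varrho,z)\,\sigma_\omega Y\big)$,
the operator $P$ acts as
$$
P_m=\begin{pmatrix}\partial_z&\partial_\varrho+m/\varrho\\
\partial_\varrho-m/\varrho&-\partial_z\end{pmatrix},
$$
and the measure $dx$ becomes $d\varrho\,dz$. The weights $r$ and $s$ do not
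depend on $\omega$. By orthogonality, it is enough to prove \eqref{E:bil}
for $\C^2$-valued functions on the half-plane $\varrho>0$, with $P_m$ in
place of $P$.

If $n=2$, then $S^0=\{\pm1\}$ and $m=0$, and we choose every $Y$ to be even
or odd in $\omega$. The coefficients $g_1$, $g_2$ are then smooth up to the
axis $\varrho=0$. On the axis, $g_2=0$ if $Y$ is even, and $g_1=0$ if $Y$ is
odd.

The substitution $(g_1,g_2)(\varrho,z)\mapsto(g_2,g_1)(\varrho,-z)$ turns
$P_m$ into $P_{-m}$, and interchanges $r$ with $s$. For $n=2$ it also
interchanges the two boundary conditions. Since \eqref{E:bil} is symmetric
under $(g,r)\leftrightarrow(h,s)$, we may assume from now on that
\begin{equation}\label{E:ell}
m\ge0,\qquad \ell:=m+\tfrac12\ge k\ge\gamma,
\end{equation}
and that $g$, $h$ are {\it admissible\/} in the following sense. They are
smooth and compactly supported in the closed half-plane. If $n\ge3$, they
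vanish near the axis. If $n=2$, they vanish near $a$ and $b$, and
$g_2=h_2=0$ on the axis.

Next, we introduce elliptic coordinates
$$
z+i\varrho=\cosh(\xi+i\eta),\qquad
(\xi,\eta)\in\Pi=(0,\infty)\times(0,\pi),
$$
and abbreviate $C=\cosh\xi$, $S=\sinh\xi$. The map is conformal, and
\begin{equation}\label{E:coord}
\begin{gathered}
r=C+\cos\eta,\qquad s=C-\cos\eta,\\
rs=S^2+\sin^2\eta,\qquad d\varrho\,dz=rs\,d\xi\,d\eta .
\end{gathered}
\end{equation}
Let $\theta,\theta'\in[0,\pi]$ be the polar angles about $b$ and $a$, so
that $z+1=r\cos\theta$ and $z-1=s\cos\theta'$. We define $G=(G_+,G_-)$ and
$H=(H_+,H_-)$ by
$$
g=r^{-1/2}\,O(\theta/2)\,G,\qquad h=s^{-1/2}\,O(\theta'/2)\,H,\qquad
O(\varphi)=\begin{pmatrix}\cos\varphi&-\sin\varphi\\
\sin\varphi&\cos\varphi\end{pmatrix}.
$$
By \eqref{E:coord},
\begin{equation}\label{E:norms}
\begin{gathered}
\iint\frac{|g|^2}s\,d\varrho\,dz=\iint_\Pi|G|^2\,d\xi\,d\eta,\qquad
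\iint\frac{|h|^2}r\,d\varrho\,dz=\iint_\Pi|H|^2\,d\xi\,d\eta,\\
|\langle g,h\rangle|\le\iint_\Pi\sqrt{rs}\,|G|\,|H|\,d\xi\,d\eta .
\end{gathered}
\end{equation}
Finally, we set
$$
U_\pm(\xi)=\frac{m^2\mp m\,C}{S^2},\qquad
Z_\pm(\eta)=\frac{m^2\mp m\cos\eta}{\sin^2\eta}.
$$

\begin{lemma}\label{L:diag}
For admissible $g$ and $h$,
\begin{align}
&\iint r\,|(\kappa-P_m)g|^2\,d\varrho\,dz\notag\\
&\quad=\sum_\pm\iint_\Pi\Big(|\nabla G_\pm|^2+
\big(U_\pm+Z_\pm+\kappa^2rs\pm\kappa s\big)|G_\pm|^2\Big)\,d\xi\,d\eta,
\label{E:diagG}\\
&\iint s\,|(\kappa-P_m)h|^2\,d\varrho\,dz\notag\\
&\quad=\sum_\pm\iint_\Pi\Big(|\nabla H_\pm|^2+
\big(U_\mp+Z_\pm+\kappa^2rs\pm\kappa r\big)|H_\pm|^2\Big)\,d\xi\,d\eta,
\label{E:diagH}
\end{align}
where $\nabla=(\partial_\xi,\partial_\eta)$.
\end{lemma}

\begin{proof}
In the variables $t=\log r$ and $\theta$,
$$
P_mg=r^{-3/2}\,O(\theta/2)
\begin{pmatrix}\partial_t&\partial_\theta+m/\sin\theta\\
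\partial_\theta-m/\sin\theta&-\partial_t\end{pmatrix}G,
$$
and $d\varrho\,dz=r^2\,dt\,d\theta$. Hence the left-hand side of
\eqref{E:diagG} is the integral of
$$
\Big|(\partial_t-\kappa r)G_++\Big(\partial_\theta+\frac m{\sin\theta}\Big)G_-\Big|^2
+\Big|\Big(\partial_\theta-\frac m{\sin\theta}\Big)G_+-(\partial_t+\kappa r)G_-\Big|^2
$$
with respect to $dt\,d\theta$. After an integration by parts in $t$, the
mixed terms add up to
$$
-2\operatorname{Re}\iint\partial_\theta
\Big(\overline{G_+}\,(\partial_t+\kappa r)G_-\Big)\,dt\,d\theta .
$$
This is zero. For $n\ge3$ the reason is that $G$ vanishes near the axis. For
$n=2$, the condition $g_2=0$ on the axis means that
\begin{equation}\label{E:bc}
G_-=0\ \text{ for }\theta=0,\qquad G_+=0\ \text{ for }\theta=\pi .
\end{equation}
Expanding the remaining squares and integrating by parts, we obtain
$$
\sum_\pm\iint\Big(|\partial_tG_\pm|^2+|\partial_\theta G_\pm|^2+
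\Big(\frac{m^2\mp m\cos\theta}{\sin^2\theta}+\kappa^2r^2\pm\kappa r\Big)
|G_\pm|^2\Big)\,dt\,d\theta .
$$
The Dirichlet integral is conformally invariant, and
$dt\,d\theta=(s/r)\,d\xi\,d\eta$. So in the coordinates $\xi,\eta$ the
potential becomes
$$
\frac{rs}{\varrho^2}\,(m^2\mp m\cos\theta)+\kappa^2rs\pm\kappa s .
$$
The same computation about the point $a$ gives this expression with $r$ and
$s$ interchanged and $\theta'$ in place of $\theta$. It remains to note
that $\varrho=S\sin\eta$ and $z=C\cos\eta$, whence
\begin{gather*}
\frac{rs}{\varrho^2}=\frac1{S^2}+\frac1{\sin^2\eta},\\
\frac{rs\cos\theta}{\varrho^2}=\frac{C}{S^2}+\frac{\cos\eta}{\sin^2\eta},
\qquad
\frac{rs\cos\theta'}{\varrho^2}=-\frac{C}{S^2}+\frac{\cos\eta}{\sin^2\eta}.
\qedhere
\end{gather*}
\end{proof}

We now construct positive solutions for the potentials $Z_\pm$ and $U_\pm$.
The functions
$$
\phi_+=\sin^m\eta\,\cos\frac\eta2,\qquad \phi_-=\sin^m\eta\,\sin\frac\eta2
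$$
are positive on $(0,\pi)$, and differentiation gives
\begin{equation}\label{E:phi}
2\sin\eta\,\frac{\phi_\pm'}{\phi_\pm}=2\ell\cos\eta\mp1,\qquad
-\phi_\pm''+Z_\pm\phi_\pm=\ell^2\phi_\pm .
\end{equation}
Their counterparts in the variable $\xi$ are provided by the next lemma.

\begin{lemma}\label{L:ode}
Let $m\ge0$, $\ell=m+\frac12$, and $0<\gamma\le\ell$. There are positive
functions $f_\pm$, $\alpha$, $\beta$ on $(0,\infty)$ such that
\begin{gather}
-f_\pm''+U_\pm f_\pm=-\gamma^2f_\pm,\qquad
2S\,\frac{f_+'}{f_+}=\alpha+2m,\qquad 2S\,\frac{f_-'}{f_-}=\beta-2m,
\label{E:f}\\
\alpha\beta=4\gamma^2S^2,\qquad
4\ell\le\beta-\alpha\le4\ell+2(C-1).\label{E:ab}
\end{gather}
If $m=0$, then $f_+=\cosh\gamma\xi$ and $f_-=\sinh\gamma\xi$.
\end{lemma}

\begin{proof}
Let $w$ be the solution of
$$
w''+\frac{2m}S\,w'=\gamma^2w,\qquad w(0)=1,\quad w'(0)=0,
$$
that is, $w={}_2F_1\big(-\gamma,\gamma;\ell;\frac{1-C}2\big)$. Put
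$p=\tanh^m(\xi/2)$, so that $p'/p=m/S$. Then $(p^2w')'=\gamma^2p^2w$, which
shows that $w>0$ and $w'>0$ on $(0,\infty)$. The functions $f_+=pw$ and
$f_-=pw'/\gamma$ are positive and satisfy
\begin{equation}\label{E:sys}
f_+'-\frac mS\,f_+=\gamma f_-,\qquad f_-'+\frac mS\,f_-=\gamma f_+ .
\end{equation}
This implies \eqref{E:f} and the first relation in \eqref{E:ab}, with
$$
\alpha=2\gamma S\,\frac{f_-}{f_+},\qquad\beta=2\gamma S\,\frac{f_+}{f_-}.
$$

Let $E=\beta-\alpha$. Since $w''(0)=\gamma^2/(2\ell)$, we have
$E(\xi)\to4\ell$ as $\xi\to0$. By \eqref{E:f},
$S\,(\log(f_-/f_+))'=\frac12(E-4m)$, and therefore
\begin{equation}\label{E:ric}
S\,E'=C\,E-\tfrac12(\alpha+\beta)(E-4m),\qquad
\alpha+\beta=\sqrt{E^2+16\gamma^2S^2}.
\end{equation}

At a point where $4m\le E\le4\ell$, we have $\alpha+\beta\le4\ell\,C$,
because $\gamma\le\ell$, and also $0\le E-4m\le E/(2\ell)$. Hence $E'\ge0$
at such a point. It follows that $E$ cannot drop below its initial value
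$4\ell$.

At a point where $E\ge4m+2C$, the inequality $\alpha+\beta\ge E$ and
\eqref{E:ric} give $E'\le0$. The function $4m+2C=4\ell+2(C-1)$ is increasing
and has the same initial value as $E$. Hence $E$ cannot exceed it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:bil}]
We use Jacobi's identity: if $\Phi>0$ is smooth in $\Pi$, and
$F\in C_0^\infty(\Pi)$, then
\begin{equation}\label{E:jac}
\iint_\Pi|\nabla F|^2-\iint_\Pi\frac{-\Delta\Phi}{\Phi}\,|F|^2
=\iint_\Pi\Phi^2\,\Big|\nabla\frac F\Phi\Big|^2\ge0 .
\end{equation}
Here and until the end of the proof,
$\Delta=\partial_\xi^2+\partial_\eta^2$. We apply it with
\begin{equation}\label{E:Phi}
F=G_\pm,\quad\Phi=e^{-\kappa r}f_\pm\phi_\pm,
\qquad\text{and}\qquad
F=H_\pm,\quad\Phi=e^{-\kappa s}f_\mp\phi_\pm .
\end{equation}
For $n\ge3$ these functions $F$ belong to $C_0^\infty(\Pi)$.

For $n=2$ we have to check the boundary terms. In this case $m=0$, the
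functions in \eqref{E:Phi} are smooth up to the boundary, and $F$ vanishes
near the corners of $\Pi$. On the sides $\eta=0$, $\xi=0$, $\eta=\pi$, the
pair $(\theta,\theta')$ equals $(0,0)$, $(0,\pi)$, $(\pi,\pi)$ respectively.
By \eqref{E:bc} and its analogue for $H$,
\begin{align*}
&G_-=0\ \text{ for }\eta=0\text{ and }\xi=0,& &G_+=0\ \text{ for }\eta=\pi,\\
&H_+=0\ \text{ for }\eta=\pi\text{ and }\xi=0,& &H_-=0\ \text{ for }\eta=0 .
\end{align*}
In each of the four cases, $\Phi$ has a simple zero on exactly the listed
sides, and a vanishing normal derivative on the other sides. Thus $F/\Phi$
is smooth up to the boundary, the boundary term
$\Phi\,(\partial\Phi/\partial\mathbf n)\,|F/\Phi|^2$ vanishes, and
\eqref{E:jac} remains valid.

By \eqref{E:coord},
\begin{gather*}
\nabla r=(S,-\sin\eta),\qquad\nabla s=(S,\sin\eta),\\
|\nabla r|^2=|\nabla s|^2=rs,\qquad\Delta r=s,\qquad\Delta s=r .
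\end{gather*}
Together with \eqref{E:phi} and \eqref{E:f}, this gives, for
$\Phi=e^{-\kappa r}f_\pm\phi_\pm$,
$$
\frac{-\Delta\Phi}{\Phi}+U_\pm+Z_\pm+\kappa^2rs\pm\kappa s
=\ell^2-\gamma^2+\kappa\,v_\pm,
$$
and, for $\Phi=e^{-\kappa s}f_\mp\phi_\pm$,
$$
\frac{-\Delta\Phi}{\Phi}+U_\mp+Z_\pm+\kappa^2rs\pm\kappa r
=\ell^2-\gamma^2+\kappa\,w_\pm,
$$
where
\begin{align*}
v_\pm&=s\pm s+2S\,\frac{f_\pm'}{f_\pm}-2\sin\eta\,\frac{\phi_\pm'}{\phi_\pm},\\
w_\pm&=r\pm r+2S\,\frac{f_\mp'}{f_\mp}+2\sin\eta\,\frac{\phi_\pm'}{\phi_\pm}.
\end{align*}
Let $\delta=2\ell\,(1+\cos\eta)$ and $E=\beta-\alpha$. Substituting the
logarithmic derivatives from \eqref{E:phi} and \eqref{E:f}, we find
\begin{align*}
v_-&=\beta-\delta,& v_+&=v_-+(2s+4\ell-E),\\
w_-&=\alpha+\delta,& w_+&=w_-+(2r+E-4\ell).
\end{align*}
Since $s\ge C-1$, the two bounds for $E$ in \eqref{E:ab} show that
$v_+\ge v_-$ and $w_+\ge w_-$. Also $0\le\delta\le4\ell\le E$, so that
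$v_-$ and $w_-$ are positive.

We now combine Lemma~\ref{L:diag}, \eqref{E:jac} and \eqref{E:norms}, and
use $\ell\ge k$. The result is
\begin{equation}\label{E:lower}
\fq_{r,s}[g]+\fq_{s,r}[h]\ge
\kappa\iint_\Pi\Big((\beta-\delta)\,|G|^2+(\alpha+\delta)\,|H|^2\Big)
\,d\xi\,d\eta .
\end{equation}
The product of the two weights is estimated by means of \eqref{E:ab},
\eqref{E:ell} and \eqref{E:coord}:
\begin{align*}
(\beta-\delta)(\alpha+\delta)&=\alpha\beta+\delta\,(E-\delta)
\ge4\gamma^2S^2+\delta\,(4\ell-\delta)\\
&=4\gamma^2S^2+4\ell^2\sin^2\eta\ge4\gamma^2\,rs .
\end{align*}
Therefore the right-hand side of \eqref{E:lower} is at least
$$
4\gamma\kappa\iint_\Pi\sqrt{rs}\,|G|\,|H|\,d\xi\,d\eta
\ge4\gamma\kappa\,|\langle g,h\rangle| .
$$
This proves Lemma~\ref{L:bil}.
\end{proof}

\begin{theorem}\label{T:two}
Let $n\ge2$, $a,b\in\R^n$, and $-1<\lambda<1$. Then, for every Schwartz
function $\psi:\R^n\to\C^{2N}$,
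$$
k^2(1-\lambda^2)\int_{\R^n}\frac{|\psi|^2}{|x-a|}\,dx\le
\int_{\R^n}|x-b|\,\big|(\cH_0-\lambda)\psi\big|^2\,dx .
$$
\end{theorem}

\begin{proof}
By continuity we may assume that $a\ne b$ and $\lambda\ne0$. By the density
argument used above, we may assume that
$\psi\in C_0^\infty(\R^n\setminus\{a\})$. Put
$$
\kappa=\sqrt{1-\lambda^2},\qquad\gamma=k\,|\lambda|,\qquad\Lambda=k\kappa .
$$
Then $\Lambda^2=k^2-\gamma^2$ and $\gamma\kappa=|\lambda|\Lambda$.

We first bring the operator to triangular form. Multiplying it by a constant
unitary matrix, we get
$$
\begin{pmatrix}0&i\\ i&0\end{pmatrix}(\cH_0-\lambda)
=\begin{pmatrix}P&0\\0&P\end{pmatrix}+B,\qquad
B=\begin{pmatrix}0&-i(1+\lambda)\\ i(1-\lambda)&0\end{pmatrix}.
$$
The vectors
$$
e_1=\tfrac1{\sqrt2}\big(\sqrt{1+\lambda},\ i\sqrt{1-\lambda}\,\big),\qquad
e_2=\tfrac1{\sqrt2}\big(\sqrt{1-\lambda},\ -i\sqrt{1+\lambda}\,\big)
$$
form an orthonormal basis of $\C^2$ in which $Be_1=\kappa e_1$ and
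$Be_2=-2\lambda e_1-\kappa e_2$. Write $\psi=e_1\otimes f+e_2\otimes g$.
Then $|\psi|^2=|f|^2+|g|^2$, and
$$
\big|(\cH_0-\lambda)\psi\big|^2=|F|^2+|(\kappa-P)g|^2,\qquad
F=(\kappa+P)f-2\lambda g .
$$
Thus we have to show that
\begin{equation}\label{E:goal}
\Lambda^2J\le\int_{\R^n}r\,|F|^2\,dx+\fq_{r,s}[g],\qquad
\text{where}\quad J=\int_{\R^n}\frac{|f|^2}s\,dx .
\end{equation}

Since $f/s\in C_0^\infty$, the function $h=(\kappa-P)^{-1}(f/s)$ belongs to
the Schwartz class. It satisfies
$$
\fq_{s,r}[h]=J-\Lambda^2\int_{\R^n}\frac{|h|^2}r\,dx,
$$
and, $P$ being skew-adjoint,
$$
J=\langle f,(\kappa-P)h\rangle=\langle(\kappa+P)f,h\rangle
=\langle F,h\rangle+2\lambda\,\langle g,h\rangle .
$$
We multiply the last identity by $2\Lambda^2$, estimate the first term by
the Cauchy--Schwarz inequality, and apply Lemma~\ref{L:bil} to the pair
$g$, $\Lambda h$ in the second one:
\begin{align*}
2\Lambda^2J&\le2\Lambda^2\,|\langle F,h\rangle|
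+4\gamma\kappa\,|\langle g,\Lambda h\rangle|\\
&\le\int_{\R^n}r\,|F|^2\,dx+\Lambda^4\int_{\R^n}\frac{|h|^2}r\,dx
+\fq_{r,s}[g]+\Lambda^2\,\fq_{s,r}[h]\\
&=\int_{\R^n}r\,|F|^2\,dx+\fq_{r,s}[g]+\Lambda^2J .
\end{align*}
This is \eqref{E:goal}, and Theorem~\ref{T:two} is proved.
\end{proof}

\section{Some consequences of the two-center inequality}

For $-1<\lambda<1$, the resolvent $R_\lambda=(\cH_0-\lambda)^{-1}$ is an
isomorphism of $W_2^{-1/2}$ onto $W_2^{1/2}$. Let $A_\mu$ denote
multiplication by $V_\mu^{1/2}$, and let $A_a$ denote multiplication by
$|x-a|^{-1/2}$. By Fubini's theorem,
\begin{equation}\label{E:fub}
\|A_\mu\psi\|^2_{L_2}=\int_{\R^n}\|A_a\psi\|^2_{L_2}\,d\mu(a).
\end{equation}
Hence, by \eqref{E:kato}, $A_\mu:W_2^{1/2}\to L_2$ is bounded, and so is its
adjoint $A_\mu^*:L_2\to W_2^{-1/2}$. The operator in \eqref{E:main} is, by
definition, $A_\mu R_\lambda A_{\mu'}^*$.

We will need the ground state of a point charge. Let $0<\lambda<1$,
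$\kappa=\sqrt{1-\lambda^2}$, and $0\ne\chi\in\C^N$. Since
$P(\sigma\cdot x/|x|)=2k/|x|$, a direct computation shows that
\begin{equation}\label{E:gs}
\psi_\lambda(x)=|x|^{k\lambda-k}\,e^{-\kappa|x|}
\Big(\sqrt{1+\lambda}\;\chi,\ \ i\sqrt{1-\lambda}\;
\frac{\sigma\cdot x}{|x|}\,\chi\Big)
\end{equation}
satisfies $(\cH_0-\lambda)\psi_\lambda=k\kappa\,|x|^{-1}\psi_\lamb\!{}$,
where the last factor is again $\psi_\lambda$. This function belongs to
$W_2^{1/2}$, because $k\lambda-k>(1-n)/2$.

\begin{proof}[Proof of Theorem I]
Let $\Lambda=k\sqrt{1-\lambda^2}$. If $w\in C_0^\infty(\R^n\setminus\{b\})$,
then $\psi=R_\lambda A_b^*w$ is a Schwartz function, and
Theorem~\ref{T:two} gives $\|A_a\psi\|\le\Lambda^{-1}\|w\|$. Such $w$ are
dense in $L_2$, so that
$$
\|A_aR_\lambda A_b^*\|\le\Lambda^{-1},\qquad a,b\in\R^n .
$$
By \eqref{E:fub}, $\|A_\mu R_\lambda A_b^*\|^2\le\nu\Lambda^{-2}$. Passing
to the adjoint operator, we obtain
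\begin{equation}\label{E:half}
\|A_bR_\lambda A_\mu^*\|^2\le\nu\,\Lambda^{-2},\qquad b\in\R^n .
\end{equation}
A second application of \eqref{E:fub}, now with the measure $\mu'$, yields
$\|A_{\mu'}R_\lambda A_\mu^*\|^2\le\nu\nu'\Lambda^{-2}$. This is equivalent
to \eqref{E:main}.

For $0<\lambda<1$, the function $A_0\psi_\lambda$ is an eigenfunction of
$A_0R_\lambda A_0^*$ with the eigenvalue $\Lambda^{-1}$. Hence equality
holds in \eqref{E:main} for two charges at the same point. The case
$\lambda<0$ follows since the map $(u,v)\mapsto(v,-u)$ anticommutes with
$\cH_0$, and the case $\lambda=0$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem II]
Parts (i) and (ii) follow from Theorem I by the resolvent method of Nenciu
\cite{Nen}. Let $K_\lambda=A_\mu R_\lambda A_\mu^*$. By Theorem I,
$\|K_\lambda\|<1$ for $|\lambda|<\lambda_\nu$.

(i) We have $Q=A_\mu^*TA_\mu$, where $T=Q/V_\mu$ is a contraction in $L_2$.
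Therefore
$$
\cH_0+Q-\lambda=(\cH_0-\lambda)\big(I+R_\lambda A_\mu^*\,TA_\mu\big).
$$
For bounded operators $X$ and $Y$, the operators $I+XY$ and $I+YX$ are
invertible simultaneously. So the last factor is invertible in $W_2^{1/2}$
if and only if $I+TK_\lambda$ is invertible in $L_2$. This is the case when
$\|K_\lambda\|<1$.

(ii) By (i), the restriction of $(\cH_0+Q)^{-1}$ to $L_2$ is bounded,
symmetric and injective. Its inverse is $\cH$, which is therefore
self-adjoint. Every $\lambda$ for which $\cH_0+Q-\lambda$ is an isomorphism
lies in the resolvent set of $\cH$.

Suppose that $Q\le0$, and write $Q=-A_\mu^*T_0^2A_\mu$, where
$T_0=(-Q/V_\mu)^{1/2}$ is a Hermitian contraction. As in (i), it suffices to
show that $I-T_0K_\lambda T_0$ is invertible. The self-adjoint operator
$K_\lambda$ increases with $\lambda\in(-1,1)$, since $R_\lambda$ does. Hence
$K_\lambda\le K_0\le(\nu/k)\,I$ for $-1<\lambda\le0$. Together with the
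bound for $0\le\lambda<\lambda_\nu$, this gives the invertibility for all
$\lambda\in(-1,\lambda_\nu)$.

(iii) Let $\lambda=\lambda_\nu$, so that $k\sqrt{1-\lambda^2}=\nu$. For a
point charge, the required eigenfunction is a translate of \eqref{E:gs}.

Conversely, suppose that $(\cH_0-\lambda)\psi=V_\mu\psi$ with
$0\ne\psi\in W_2^{1/2}$. Put $u=A_\mu\psi$ and $X_b=A_bR_\lambda A_\mu^*$.
Then $\psi=R_\lambda A_\mu^*u$ and $X_bu=A_b\psi$. By \eqref{E:fub} and
\eqref{E:half},
$$
\int_{\R^n}\|X_bu\|^2\,d\mu(b)=\|u\|^2,\qquad\|X_b\|^2\le\frac1\nu .
$$
Thus, for $\mu$-almost every $b$, we have $\|X_bu\|^2=\|u\|^2/\nu$, and
consequently $X_b^*X_bu=u/\nu$. Since $A_\mu$ is injective, this means that
$\nu R_\lambda A_b^*A_b\psi=\psi$, that is,
$$
\frac{\nu\,\psi(x)}{|x-b|}=V_\mu(x)\,\psi(x)\qquad\text{for a.e. }x .
$$
If this held for two different points $b$, then $\psi$ would vanish almost
everywhere off a hyperplane, which is impossible. Hence $\mu$ is
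concentrated at one point.
\end{proof}

\begin{rem}
Let $n\ge3$. Then $V_\mu\in L_{2,loc}$, and $\cH_0+Q$ is defined on
$C_0^\infty$. Any self-adjoint extension of this operator whose domain lies
in $W_2^{1/2}$ is a restriction of $\cH$, and so coincides with $\cH$. For
$n=3$ and $Q=-V_\mu$, this property defines the distinguished extension in
\cite{ELS1}.
\end{rem}

\begin{proof}[Proof of Corollary 1]
We pass to the Schur complement, as in \cite{DES}. Let
$\lambda=\lambda_\nu$. Fix $0<\tau<1$ and $L>0$, and put
$W=\min(\tau V_\mu,L)$. For $0\le t\le1$, Theorem II applied to the measure
$\tau\mu$ shows that $\lambda$ is in the resolvent set of $\cH_0-tW$. Let
$\mathcal T_t$ be the self-adjoint operator associated with the closed form
$$
\int_{\R^n}\Big(\frac{|Pu|^2}{1+\lambda+tW}+(1-\lambda-tW)\,|u|^2\Big)\,dx,
\qquad u\in W_2^1 .
$$
Since $W$ is bounded, the bottom $e(t)$ of the spectrum of $\mathcal T_t$ is
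continuous in $t$. Moreover, $e(0)=1-\lambda>0$.

Suppose that $e(t)=0$ for some $t$. Then there are $u_j$ with
$\|u_j\|_{L_2}=1$ and $\mathcal T_tu_j\to0$ in $L_2$. The functions
$v_j=-i\,(1+\lambda+tW)^{-1}Pu_j$ belong to $W_2^1$, and
$$
(\cH_0-tW-\lambda)(u_j,v_j)=(\mathcal T_tu_j,0)\to0,
$$
a contradiction. Hence $e(1)>0$. Letting $L\to\infty$ and $\tau\to1$, we
obtain \eqref{E:hardy} by dominated convergence.

Now let $\mu$ be a probability measure. We apply \eqref{E:hardy}, with
$\nu=k$ and $\lambda_\nu=0$, to the dilates of $k\mu$ and of $u$. This gives
$$
k\int_{\R^n}V_\mu\,|u|^2\,dx\le
\int_{\R^n}\frac{|Pu|^2}{\epsilon+kV_\mu}\,dx+\epsilon\int_{\R^n}|u|^2\,dx,
\qquad\epsilon>0,
$$
and \eqref{E:hardy0} follows as $\epsilon\to0$. For $n=3$ it says that
$\nu_1\ge1$. The opposite inequality was recalled in the Introduction.
\end{proof}

We conclude by restating the two-center inequality in terms of Sobolev
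multipliers. Let $\cH_0(p)$, $p\in\R^n$, be the symbol of $\cH_0$.

\begin{corollary}\label{C:mult}
Let $n\ge2$, $c\in\R^n$, $-1<\lambda<1$, and
$Q(p)=e^{ic\cdot p}\,(\cH_0(p)-\lambda)^{-1}$. Then, for all
$u,v\in C_0^\infty(\R^n;\C^{2N})$,
$$
|\langle Qu,v\rangle|\le\frac1{k\sqrt{1-\lambda^2}}\;
\big\|(-\Delta)^{1/4}u\big\|_{L_2}\,\big\|(-\Delta)^{1/4}v\big\|_{L_2}.
$$
The constant is sharp for $c=0$.
\end{corollary}

\begin{proof}
For Schwartz functions $f$ and $g$, Theorem I with two point charges gives
$$
|\langle R_\lambda f,g\rangle|\le\frac1{k\sqrt{1-\lambda^2}}\;
\big\||x-b|^{1/2}f\big\|_{L_2}\,\big\||x-a|^{1/2}g\big\|_{L_2},
$$
and the constant is sharp for $a=b$. It remains to take $a=c$, $b=0$, and to
let $u$ and $e^{-ic\cdot p}v$ be the unitary Fourier transforms of $f$ and
$g$.
\end{proof}

For $n=3$ and $\lambda=0$ the constant in Corollary~\ref{C:mult} equals $1$.
If $Q$ is replaced by its pointwise norm $(1+|p|^2)^{-1/2}$, the best
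constant becomes Kato's $\pi/2$, and the argument of this section reaches
only the charges $\nu<2/\pi$.

\begin{thebibliography}{ELS3}

\bibitem[ADV]{ADV} N. Arrizabalaga, J. Duoandikoetxea, and L. Vega,
{\it Self-adjoint extensions of Dirac operators with Coulomb type
singularity}, J. Math. Phys. {\bf54} (2013), 041504.

\bibitem[CPV]{CPV} B. Cassano, F. Pizzichillo, and L. Vega,
{\it A Hardy-type inequality and some spectral characterizations for the
Dirac--Coulomb operator}, Rev. Mat. Complut. {\bf33} (2020), 1--18.

\bibitem[DSS]{DSS} R. Delanghe, F. Sommen, and V. Sou\v cek,
{\it Clifford Algebra and Spinor-Valued Functions}, Kluwer, Dordrecht, 1992.

\bibitem[DELV]{DELV} J. Dolbeault, M.~J. Esteban, M. Loss, and L. Vega,
{\it An analytical proof of Hardy-like inequalities related to the Dirac
operator}, J. Funct. Anal. {\bf216} (2004), 1--21.

\bibitem[DES]{DES} J. Dolbeault, M.~J. Esteban, and \'E. S\'er\'e,
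{\it On the eigenvalues of operators with gaps. Application to Dirac
operators}, J. Funct. Anal. {\bf174} (2000), 208--226.

\bibitem[ELS1]{ELS1} M.~J. Esteban, M. Lewin, and \'E. S\'er\'e,
{\it Dirac--Coulomb operators with general charge distribution I.
Distinguished extension and min-max formulas}, Ann. Henri Lebesgue {\bf4}
(2021), 1421--1456.

\bibitem[ELS2]{ELS2} M.~J. Esteban, M. Lewin, and \'E. S\'er\'e,
{\it Dirac--Coulomb operators with general charge distribution II. The
lowest eigenvalue}, Proc. London Math. Soc. (3) {\bf123} (2021), 345--383.

\bibitem[ELS3]{ELS3} M.~J. Esteban, M. Lewin, and \'E. S\'er\'e,
{\it Which nuclear shape generates the strongest attraction on a
relativistic electron? An open problem in relativistic quantum mechanics},
Mathematics Going Forward, Lecture Notes in Math., vol. 2313, Springer,
Cham, 2023.

\bibitem[EPS]{EPS} W.~D. Evans, P. Perry, and H. Siedentop,
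{\it The spectrum of relativistic one-electron atoms according to Bethe and
Salpeter}, Comm. Math. Phys. {\bf178} (1996), 733--746.

\bibitem[He]{He} I.~W. Herbst,
{\it Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$},
Comm. Math. Phys. {\bf53} (1977), 285--294.

\bibitem[Kat]{Kat} T. Kato,
{\it Holomorphic families of Dirac operators}, Math. Z. {\bf183} (1983),
399--406.

\bibitem[MV]{MV} V.~G. Maz'ya and I.~E. Verbitsky,
{\it The form boundedness criterion for the relativistic Schr\"odinger
operator}, Ann. Inst. Fourier (Grenoble) {\bf54} (2004), 317--339;
arXiv:math-ph/0309031.

\bibitem[Nen]{Nen} G. Nenciu,
{\it Self-adjointness and invariance of the essential spectrum for Dirac
operators defined as quadratic forms}, Comm. Math. Phys. {\bf48} (1976),
235--247.

\bibitem[Tix]{Tix} C. Tix,
{\it Strict positivity of a relativistic Hamiltonian due to Brown and
Ravenhall}, Bull. London Math. Soc. {\bf30} (1998), 283--290.

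\end{thebibliography}

\end{document}
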